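# Finite-time collision and rebound of a smooth viscoelastic solid in a Navier–Stokes fluid with slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth viscoelastic bulk solid, immersed in a two-dimensional incompressible Navier–Stokes fluid with Navier- or full-slip boundary conditions, can hit the smooth wall of its container in finite time and then leave it again. No external force acts. The solutions are strong throughout: the curvature and the acceleration of the solid stay bounded, and no contact force appears. They exist for all densities, viscosities and friction coefficients, and have arbitrarily small energy. The proof combines weighted estimates that are uniform in the width of the gap with a fixed point argument that prescribes the minimal gap instead of the initial one.

## 1. Introduction

This work asks whether a deformable solid moving in a viscous incompressible fluid can reach the wall of its container. Building on [BKS], Češík, Kampschulte and Schwarzacher [CKS] constructed weak solutions for a viscoelastic bulk solid coupled to the Navier–Stokes equations by slip conditions, up to the first collision. Slip is expected to permit collisions, but whether they ever occur in such a model was left open. We show that they do.

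Without slip, lubrication prevents contact for a rigid disc [Hi] and for elastic beams [GrH, Li]. This is the Cox–Brenner paradox. Rigid bodies do collide if they are rough [GH10], and a rigid ball collides if the fluid slips [GHW], because slip weakens the singularity of the drag [GH12]. For elastic structures, the closest result is due to Tawri and Ward [TW]. They obtain contact for a beam over a channel with slip, driven by a prescribed outflow and pressure difference. The weak solutions of [CGH, KMT] allow contact but do not decide whether it happens. Detachment is known for a plate over a compressible fluid [Tr], and rebound without contact is studied in [GSST]. We know of no earlier proof of a collision for a smooth deformable bulk solid in a viscous incompressible fluid.

The solid is described by a deformation $\eta(t):Q\to\Omega\subset\mathbb R^2$. The fluid occupies $\Omega(t)=\Omega\setminus\eta(t,\overline Q)$ and has velocity $v$ and stress $\mathbb S=2\nu\varepsilon v-\pi I$, where $\varepsilon v$ is the symmetric gradient. The equations are

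$$
\begin{aligned}
\rho_s\partial_{tt}\eta+DE(\eta)+D_2R(\eta,\partial_t\eta)&=0&&\text{in }Q,\\
\rho_f(\partial_tv+v\cdot\nabla v)=\operatorname{div}\mathbb S,\qquad \operatorname{div}v&=0&&\text{in }\Omega(t),\\
v_{\rm rel}\cdot n=0,\qquad(\mathbb Sn)_{\rm tan}+a\,v_{\rm rel}&=0&&\text{on }\partial\Omega(t).
\end{aligned}\tag{1.1}
$$

Here $v_{\rm rel}=v-\partial_t\eta\circ\eta^{-1}$ on the interface and $v_{\rm rel}=v$ on the wall. On the interface the tractions balance and the solid hyperstress vanishes. These conditions are contained in Definition 3.1.

**Theorem 1.1.** *Let $\rho_s,\rho_f,\nu>0$ and $a\ge0$, and assume (G), (E), (R) below. There are $T_0,C>0$ and $p>2$ such that, for every sufficiently small $\delta>0$, problem (1.1) has a strong solution on $[0,T_0]$ for which $h(t)=\operatorname{dist}(\eta(t,Q),\partial\Omega)$ satisfies*

$$
h(0)\ge\delta^2/C,\qquad h(t_*)=0\ \text{ for some }t_*\in(0,T_0),\qquad h(T_0)\ge\delta^2/C .
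$$

*Contact takes place at a single point, and $h(t)\le C\delta^2|t-t_*|^{10/3}$. On the whole interval,*

$$
\|\eta-\mathrm{id}\|_{L^\infty W^{3,p}}\le C\delta^{3/5},\qquad
\|\eta-\mathrm{id}\|_{W^{2,\infty}H^2}+\|v\|_{L^\infty H^1}+\|\partial_tv+v\cdot\nabla v\|_{L^\infty L^2}\le C\delta .
$$

Since $W^{3,p}\subset C^2$, the collision is not caused by a loss of regularity of the shape. The solutions are reflection symmetric and touch the wall with zero speed. We do not prove collision for an open set of data or in three dimensions, and we make no uniqueness claim.

Section 2 contains the estimates in the narrow gap. Section 3 defines strong solutions and rewrites the problem on a fixed space. Section 4 constructs the solutions.

### 1.1. Assumptions on geometry, energy and dissipation

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, represented by $|s|\le\pi$. Put $\mathbf o(s)=(\sin s,-\cos s)$, $e=(0,1)$ and $\mathsf S=\operatorname{diag}(-1,1)$.

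**(G)** $Q=\{r\mathbf o(s):0\le r<r_Q(s)\}$ and $\Omega=\{r\mathbf o(s):0\le r<r_\Omega(s)\}$, with $r_Q,r_\Omega$ smooth, positive and even. The function $\bar h=r_\Omega-r_Q$ is positive for $s\ne0$, and $\bar h(0)=0<\bar h''(0)$.

Thus the reference configuration is placed so that it touches the wall at $P=r_Q(0)\mathbf o(0)$. A disc inside a disc of less than twice its radius is an example.

**(E)** $E(\eta)=\int_QW_1(\nabla\eta)+W_2(\nabla^2\eta)\,dx$. Near $I$, the density $W_1$ is smooth and satisfies $W_1(\mathsf SF\mathsf S)=W_1(F)$. Moreover $DW_1(I)=0$ and $D^2W_1(I)[F,F]\ge c|F+F^T|^2$ with $c>0$. Near $0$ we have $W_2(G)=\frac\kappa2|G|^2$ with $\kappa>0$.

**(R)** $R(\eta,b)=\int_Q|\nabla b^T\nabla\eta+\nabla\eta^T\nabla b|^2dx$.

An example is

$$
W_1(F)=\tfrac18|F^TF-I|^2+(\det F)^{-k}+k\det F,\qquad W_2(G)=\tfrac\kappa2|G|^2+(|G|-1)_+^q .
$$

The term $k\det F$ only shifts the pressure, because the area of the solid is conserved. This is therefore the isotropic model case of [CKS], with the degenerate term $|G|^q/q$ replaced by a nondegenerate one of the same growth. The degenerate term itself is not covered.

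### 1.2. The approximation

The construction is guided by the following heuristic. If the gap is $\sigma^2$, the drag under slip is comparable to $-\dot\sigma$ and acts on a length $\sigma$. It changes the curvature of the solid by about $|\dot\sigma|\log(1/\sigma)$. So the body flattens unless $\dot\sigma$ vanishes together with $\sigma$. This happens automatically if $\sigma$ is positive on a fixed time interval and $\ddot\sigma$ is controlled, as in the inequalities of Glaeser [Gl] and Lions–Villani [LV].

**Minimal gap – $m$ level.** We prescribe $\min\sigma=m>0$ and let the initial gap be determined by the solution. The resulting problem is solved by degree theory, with bounds independent of $m$.

**Amplitude – $\delta$ level.** The data are prepared by a force of size $\delta$ in an auxiliary phase, which is later discarded. As $\delta\to0$, the drag is described by a linear problem for a body pinned at $P$. We use that problem to place the minimum of $\sigma$ inside an interval where the force is off. Then we fix $\delta$ and let $m\to0$.

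## 2. Preliminaries

The symbols $\lesssim$ and $\approx$ hide constants that depend only on the geometry, the material and fixed exponents. All vector fields are *symmetric*, meaning that they commute with $\mathsf S$. Along $\partial Q$, parametrized by $s$, their first component is odd and their second is even.

### 2.1. Configurations close to contact

Let $U$ be the space of symmetric $u\in H^1(Q;\mathbb R^2)$ with $\int_Q\operatorname{div}u=0$. For small $u\in U$ put

$$
\eta=\eta_u=x+u+c(u)(x-P),\qquad c(u)=\Big(1-\frac1{|Q|}\int_Q\det\nabla u\Big)^{1/2}-1 .
$$

Then $\int_Q\det\nabla\eta=|Q|$ and $\nabla^2\eta=\nabla^2u$. We call $u$ *admissible* if $\|u\|_{C^2}\le\epsilon_0$ and $u(P)=\sigma^2e$ for some $\sigma\ge0$. Here $\epsilon_0$ is a small fixed constant.

Let $\Gamma(s,y)=(r_\Omega(s)-y)\mathbf o(s)$. We identify $\mathcal C=\mathbb T\times(0,n_0)$ with a collar of $\partial Q$ in $Q$ through $(s,n)\mapsto\Gamma(s,\bar h(s)+n)$. For $f$ on $\mathcal C$ we write $f_0=f(\cdot,0)$.

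Put $(X,Y)=\Gamma^{-1}\circ\eta$ on $\mathcal C$. The gap $Y_0$ is even and $C^2$-close to $\bar h$, and $Y_0(0)=\sigma^2$. Hence $Y_0\approx\sigma^2+s^2$. Define

$$
\hat\sigma=\Big(\int_{\mathbb T}\frac{ds}{Y_0}\Big)^{-1}\approx\sigma,\qquad
\ell(s)=(\hat\sigma^2+\bar h(s))^{1/2}\approx\sigma+|s|. \tag{2.1}
$$

We use $\hat\sigma$ here because it will have one more time derivative than $\sigma$.

### 2.2. The fluid domain

On the strip $S=\mathbb T\times(0,1)$, with variables $(s,z)$, put

$$
d\mu=\ell^2ds\,dz,\qquad \partial=(\partial_1,\partial_2)=(\partial_s,\ell^{-2}\partial_z),\qquad
\mathbf d\psi=(\partial\psi,\ell^{-1}\psi),\qquad \mathbf D\psi=(\partial_i\partial_j\psi,\ell^{-1}\mathbf d\psi).
$$

We write $\|\cdot\|_r$ for the norm of $L^r(S,\mu)$. If $\sigma=0$, the segment $s=0$ is removed from $S$. A *weight* is one of the functions

$$
\omega=\ell^{-\theta}\quad(0\le\theta\le1),\qquad \omega_*=(\sigma^{1/2}+\ell^{0.52})^{-1}.
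$$

In the variable $\tilde s$ with $d\tilde s=ds/\ell^2$, the strip is a union of unit squares, called *cells*. On each cell $\ell$ is comparable to a constant. Summing the Sobolev inequality over the cells gives

$$
\|w\ell^{4/r_1-4/r_2}f\|_{r_2}\lesssim\|w(|f|+\ell^2|\partial f|)\|_{r_1}. \tag{2.2}
$$

This holds if $r_1\le r_2$ and $W^{1,r_1}\subset L^{r_2}$ in the plane, for any $w=\omega^{\pm1}\ell^k$. If $\psi$ vanishes at $z=0$ and $z=1$, then for each $s$,

$$
\big\|\ell^{-2}|\partial\psi|+\ell^{-4}|\psi|\big\|_{L^r(dz)}\lesssim\|\mathbf D\psi\|_{L^r(dz)}. \tag{2.3}
$$

For odd $f$ and $2\le r<\infty$ we also have

$$
\||s|^{-1/r}f\|_{L^r(\mathbb T)}+\Big\||s|^{-1-1/r}\int_0^sf\Big\|_{L^r(\mathbb T)}\lesssim\|f\|_{H^{1/2}(\mathbb T)}. \tag{2.4}
$$

Indeed, $f$ has mean zero on each dyadic set $\{d/2<|s|<d\}$. The first bound follows by summing the scale-invariant Sobolev–Poincaré inequalities on these sets. The second follows from Hardy's inequality.

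Fix $y_0>0$ with $y_0\ell^2<n_0$, and $k\in C_c^\infty(0,y_0)$ with $\int k=1$ and $\int yk=0$. For $f$ on $\mathcal C$ put

$$
\mathcal Ef(s,z)=\int f\big(s,y(1-z)\ell(s)^2\big)k(y)\,dy .
$$

Let $\mathcal Mf(s,z)$ be the sum of the averages of $|f(s,\cdot)|$ over $(0,y_0\ell^2)$ and over $(0,y_0(1-z)\ell^2)$. By Hardy's inequality, $\|\mathcal Mf\|_r\lesssim\|f\|_{L^r(\mathcal C)}$ for $1<r\le\infty$.

**Lemma 2.1 (Extension).** *For every smooth kernel compactly supported in $(0,y_0)$ with $\int yk=0$,*

$$
\begin{gathered}
|\partial^i\mathcal Ef|\lesssim\mathcal M\nabla^if\quad(i=1,2),\qquad
|\mathbf d(z\mathcal Ef)|\lesssim\ell^{-2}|f_0|+\mathcal M\nabla f,\\
|\mathbf D(z\mathcal Ef)|\lesssim\ell^{-3}|f_0|+\ell^{-2}|f_0'|+\mathcal M\nabla^2f .
\end{gathered}\tag{2.5}
$$

*Proof.* Indicating the kernel by a subscript, we have

$$
\partial_2\mathcal E_kf=-\mathcal E_{yk}\partial_nf,\qquad
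\partial_1\mathcal E_kf=\mathcal E_k\partial_sf+(1-z)\bar h'\,\mathcal E_{yk}\partial_nf .
$$

Since $\int yk=0$, Taylor's formula gives $|\mathcal E_{yk}\partial_nf|\lesssim\ell^2\mathcal M\nabla^2f$ and $|\mathcal E_kf-f_0\int k|\lesssim\ell^{2i}\mathcal M\nabla^if$ for $i=1,2$. Differentiate once more and use $|\bar h'|\lesssim\ell$. ∎

The fluid domain is parametrized by $\Phi=\Gamma(\mathcal EX,z\mathcal EY)$. The formulas above give

$$
\partial\mathcal EX=(1,0)+O(\epsilon_0),\qquad \partial_2(z\mathcal EY)=Y_0/\ell^2+O(\epsilon_0).
$$

Thus $\mathcal EX$ is increasing in $s$, and $z\mathcal EY$ is increasing along the level curves of $\mathcal EX$. So $\Phi$ is a diffeomorphism onto $\Omega\setminus\eta(\overline Q)$. It satisfies $\Phi(\cdot,1)=\eta|_{\partial Q}$ and

$$
J:=\det\partial\Phi\approx1,\qquad|\partial\Phi|\lesssim1,\qquad|\partial^2\Phi|\lesssim\ell^{-1}. \tag{2.6}
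$$

### 2.3. Spaces of velocities

A *generalized velocity* is a pair $\xi=(\phi,\psi_0)$, where $\phi\in U$ and $\psi_0$ is a function on $S$ that is odd in $s$ and vanishes at $z=0,1$. Writing $x\times y=x_1y_2-x_2y_1$, set

$$
b=\phi+c'(u)[\phi](x-P),\qquad j=b\times\partial_s\eta\ \text{ on }\partial Q,\qquad q(s)=\int_0^sj .
$$

The flux $j$ is even and has mean zero, so $q$ is odd and periodic. Let $\mathsf q$ be its bounded harmonic extension to $\mathbb T\times(0,\infty)$. Define the fluid velocity $v$, with $\hat v=v\circ\Phi$, by

$$
\psi=\psi_0+z\mathcal E\mathsf q,\qquad
\hat v=\mathsf V\xi:=J^{-1}(\partial_2\psi\,\partial_1\Phi-\partial_1\psi\,\partial_2\Phi). \tag{2.7}
$$

Then $v$ has stream function $\psi\circ\Phi^{-1}$. It is tangent to the wall and has the same normal component as $b$ on the interface. We put $\mathsf L\xi=(\partial\hat v,\ell^{-1}\hat v,\ell^{-1}b|_{\partial Q})$. The objects attached to a test velocity $\zeta=(\phi',\psi_0')$ carry a prime.

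Regarding traces on $\partial Q$ as functions on $S$, define $[\xi]=|\mathbf D\psi_0|+\ell^{-2}|\phi_2|+\ell^{-1}|\phi|$ and

$$
\|\xi\|_{\omega,r}=\|\omega[\xi]\|_r+\|\phi\|_{H^2},\qquad
|\xi|_{\omega,r}=\|\omega^{-1}[\xi]\|_r+\|\phi\|_{W^{1,r}} .
$$

The first norm is used for solutions and the second for test functions. We omit $r=2$, and write $\theta$ for the weight $\ell^{-\theta}$. The spaces $V$ and $Z$ are defined by the norms

$$
\|\xi\|_V=|\xi|_0,\qquad\|\xi\|_Z=\|\ell\mathbf D\psi_0\|_{3/2}+\|\phi\|_{W^{1,3/2}} .
$$

Note that $\|\xi\|_Z\lesssim|\xi|_{\omega,r}$ for $r\ge3/2$. For $\sigma>0$ these spaces do not depend on $u$, although their norms do.

Let $2\le r\le15/7$. For the translation $\mathbf e=(e,0)$, direct integration gives

$$
\|\mathbf e\|_{\theta,r}\approx\sigma^{3/r-2-\theta},\qquad|\mathbf e|_{3/10}\approx\sigma^{-1/5},\qquad|\mathbf e|_{\omega_*}\approx1 . \tag{2.8}
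$$

If $\phi(P)=0$, then

$$
\|(\phi,0)\|_{1/2}\lesssim\|\phi\|_{H^2},\qquad
\|(\phi,0)\|_{1,r}\lesssim\|\phi\|_{W^{2,6}},\qquad
|(\phi,0)|_{3/10}\lesssim\|\phi\|_{W^{2,8/7}} . \tag{2.9}
$$

The first bound follows from (2.4). The second uses $W^{2,6}\subset C^{1,2/3}$ and the evenness of $\phi_2$. The third uses $W^{2,8/7}\subset C^{1/4}\cap H^1$.

The mass and dissipation forms are

$$
\begin{aligned}
M(\xi,\zeta)&=\rho_s\int_Qb\cdot b'+\rho_f\int v\cdot v',\\
B(\xi,\zeta)&=D_2R(\eta,b)\langle b'\rangle+2\nu\int\varepsilon v:\varepsilon v'+a\int v_{\rm rel}\cdot v'_{\rm rel}\,dS .
\end{aligned}
$$

The fluid integrals are over the fluid domain and its boundary. We have $\hat v(s,1)=\int_0^1(\hat v+z\ell^2\partial_2\hat v)\,dz$, and similarly at $z=0$. Hence the fluid part of $B$, including friction, is a $\mu$-integral of products of $\mathsf L\xi$, $\mathsf L\zeta$ and averages of these in $z$. Its coefficients are smooth bounded functions of $\ell$ and $\partial\Phi$.

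**Lemma 2.2 (Uniform bounds and Korn inequality).** *For admissible $u$ and $2\le r\le15/7$,*

$$
\|\omega\mathsf L\xi\|_r\lesssim\|\xi\|_{\omega,r},\qquad
\|\omega^{-1}\mathsf L\zeta\|_{r'}\lesssim|\zeta|_{\omega,r'},\qquad
M(\zeta,\zeta)\lesssim\|\zeta\|_Z^2 . \tag{2.10}
$$

*In particular $|B(\xi,\zeta)|\lesssim\|\xi\|_{\omega,r}|\zeta|_{\omega,r'}$. Moreover $B(\xi,\xi)\approx\|\xi\|_V^2$. Every symmetric pair $(b,v)\in H^1\times H^1$ with $\operatorname{div}v=0$ and $v_{\rm rel}\cdot n=0$ comes from some $\xi\in V$.*

*Proof.* On $\partial Q$ we have $|\partial_s\eta_2|\lesssim|s|$ and $(x-P)_2=O(s^2)$. Hence $\ell^{-2}|j|\lesssim[\xi]+\|\phi\|_{W^{1,1}}$. Hardy's inequality bounds $\ell^{-3}q$ by $\ell^{-2}j$ in each of the weighted norms. Further, $\|\mathsf q\|_{W^{2,t}(\mathcal C)}\lesssim\|\phi\|_{W^{1,t}}$ for $1<t<\infty$, while $\omega^{-1}$ is bounded and $\omega\in L^{5/2}(\mu)$. Now (2.5) and (2.6) give the first two bounds.

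For the third, (2.2) and (2.3) give $\|\mathbf d\psi_0\|_2\lesssim\|\ell\mathbf D\psi_0\|_{3/2}$. In addition,

$$
\|\mathbf d(z\mathcal E\mathsf q)\|_2\lesssim\|q/\ell\|_{L^2(\mathbb T)}+\|q\|_{H^{1/2}(\mathbb T)}\lesssim\|j\|_{L^2(\mathbb T)}. \tag{2.11}
$$

We turn to coercivity. The rescaled images of the cells are uniformly bi-Lipschitz to a square. On each of them, Korn's inequality gives a skew matrix $\mathsf A$ with $\|\nabla v-\mathsf A\|_{L^2}\lesssim\|\varepsilon v\|_{L^2}$. Extend the normal of the wall smoothly. The function $v\cdot n$ vanishes on the wall, whereas $\mathsf An$ is tangential to it. The Poincaré and trace inequalities therefore give $\|\mathsf A\|_{L^2}\lesssim\|\varepsilon v\|_{L^2}+\|v\|_{L^2}$ on small cells. On the other cells this is the usual Korn inequality. Summing, and applying Hardy's inequality in $s$ to $\hat v$, we find

$$
\|\partial\hat v\|_2+\|\ell^{-1}\hat v\|_2\lesssim\|\varepsilon v\|_{L^2}+\|\hat v\|_2 .
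$$

The last term can be dropped. Otherwise there are configurations and fields with left-hand side equal to one and $\varepsilon v_n\to0$. The norm of $\hat v_n$ on $\{\ell<d\}$ is at most $d$. So a subsequence converges to a nonzero symmetric rigid motion tangent to $\partial\Omega$. Such a motion is a multiple of $e$, which is impossible.

Thus $B(\xi,\xi)$ controls $\|\mathbf D\psi\|_2^2$. It also controls $\|\ell^{-2}j\|_2^2$, because $j=\int_0^1\ell^2\partial_2\partial_1\psi\,dz$. Korn's inequality for symmetric fields on $Q$ controls $\nabla b$, and $j$ controls the remaining constant in $b$. Since $|b_2|\lesssim|j|+\ell|b|$, we control $(\phi,0)$ in $V$, and then $\psi_0$.

The same bounds apply to the stream function of any pair $(b,v)$ as in the statement, normalized to vanish on the wall. That function is odd. When $\sigma=0$, the bound on $\ell^{-1}\hat v$ forces its trace on the solid to vanish at $s=0$. So its trace is $q$, which proves the last assertion. ∎

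### 2.4. Two elliptic estimates

**Lemma 2.3 (Fluid).** *There is $p\in(2,15/7]$ with the following property. Let $\sigma>0$, $r\in\{2,p\}$ and $w=\omega^{\pm1}$. If $(0,\psi_0)\in V$ and*

$$
|B((0,\psi_0),(0,\psi_0'))|\le\Lambda\|w^{-1}\mathbf D\psi_0'\|_{r'}\quad\text{for all }\psi_0',
$$

*then $\|w\mathbf D\psi_0\|_r\lesssim\Lambda$.*

*Proof.* Choose $\tilde w\approx w\ell^{4/r-2}$, constant where $\ell\ge\ell_0$, with $|\partial_s^i\tilde w|\lesssim\ell^{-i}\tilde w$ for $i=1,2$. By (2.3), commuting $\mathbf D$ with $\tilde w^{\pm1}$ costs a relative error $O(\ell_0)$. Consider the form

$$
(\psi,\psi')\mapsto B\big((0,\ell^2\tilde w^{-1}\psi),(0,\ell^2\tilde w\psi')\big)
$$

in the variables $(\tilde s,z)$. Let $X_t$ be the odd functions in $W^{2,t}\cap W^{1,t}_0$ on this flat cylinder of height one. The form is bounded on $X_t\times X_{t'}$ for $3/2\le t\le3$. For small fixed $\ell_0$, it is coercive on $X_2$ by Lemma 2.2. All these constants are uniform.

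By odd reflection in $z$, the spaces $X_t$ form a complex interpolation scale, uniformly in the length of the cylinder. We apply Šneĭberg's theorem [ABES, Theorem A.1]: an operator bounded between two complex interpolation scales and invertible at one interior index is invertible at nearby indices. The size of the neighbourhood and the norm of the inverse depend only on the given bounds, and the inverses are consistent. This yields $p$ and the estimate. ∎

Fix this $p$, and put $1/r_*=1/2-1/p$ and $\theta_p=1-3/r_*$. Then $r_*\ge30$. By Lemmas 2.2 and 2.3, for $r\in\{2,p\}$,

$$
|B(\xi,\zeta)|\le\Lambda|\zeta|_{\omega,r'}\ \text{ for all }\zeta=(0,\psi_0')
\quad\Longrightarrow\quad\|\xi\|_{\omega,r}\lesssim\Lambda+\|(\phi,0)\|_{\omega,r}. \tag{2.12}
$$

Let $\mathbf e^*=(e,\psi^*)$ be $B$-orthogonal to all $(0,\psi_0')$. This is the Stokes flow driven by a translation, whose dissipation is the drag coefficient as in [GH12]. By Lemma 2.3 and (2.8),

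$$
B(\mathbf e^*,\mathbf e^*)\approx\sigma^{-1},\qquad|\mathbf e^*|_{3/10}\lesssim\sigma^{-1/5},\qquad|\mathbf e^*|_{\omega_*}\lesssim1 . \tag{2.13}
$$

The linearized elastic form is

$$
A(u,\phi)=\int_Q\kappa\nabla^2u:\nabla^2\phi+D^2W_1(I)[\nabla u,\nabla\phi].
$$

On $U\cap H^2$ it satisfies $A(u,u)\approx\|\nabla u\|_{H^1}^2$ and $A(u,e)=0$.

**Lemma 2.4 (Solid).** *Let $i\in\{1,2\}$ and $2\le r<\infty$. Suppose $g\in U\cap H^2$, $g(P)=0$ and $|A(g,\phi)|\le\Lambda\|\phi\|_{W^{i,r'}}$ for all $\phi\in U\cap H^2$. Then $\|g\|_{W^{4-i,r}}\lesssim\Lambda$.*

*Proof.* Testing with $g$ bounds it in $H^2$, so the first-order term can be moved to the right-hand side. The restriction to $U$ is removed by symmetry and by subtracting a multiple of $x-P$ from $\phi$.

The coercive form $\int\nabla^2g:\nabla^2\phi+g\cdot\phi$ defines a regular elliptic boundary value problem. Its solution operator maps $L^r$ into $W^{4,r}$ for $1<r<\infty$ [ADN]. By duality and interpolation with boundary conditions [Se], it maps $(W^{i,r'})^*$ into $W^{4-i,r}$. ∎

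### 2.5. Time derivatives

Let $u(t)$ be admissible, with $\sigma>0$, $\|\dot u\|_{W^{2,6}}\le\epsilon\le1$ and $\ddot u\in H^2$. A dot on an operator denotes its derivative at fixed arguments. Put

$$
\lambda=\frac{\sigma|\dot\sigma|}{\ell^2}+\frac{\epsilon}{\ell^{1/3}},\qquad
\alpha=\epsilon^{1/2}+\frac{|\dot\sigma|}{\sigma^{1/2}},\qquad
\beta=\alpha^2+|\ddot\sigma|+\|\ddot u\|_{H^2}.
$$

Then $\lambda\lesssim\alpha\ell^{-1/2}$, $\|\lambda\|_6\lesssim\alpha$ and $\lambda\ell\omega_*\lesssim\alpha$.

**Lemma 2.5 (Derivatives of the forms).** *For weights $\omega,\omega'$ with $\omega'\lesssim\ell^{-2/3}$,*

$$
|\dot B(\xi,\zeta)|\lesssim\sup(\lambda\omega'/\omega)\,\|\xi\|_\omega|\zeta|_{\omega'},\qquad
|\ddot B(\xi,\zeta)|\lesssim\beta\,(\|\xi\|_1+\|\xi\|_{\theta_p,p})\|\zeta\|_V, \tag{2.14}
$$

$$
|\dot M(\xi,\zeta)|\lesssim(|\dot\sigma|+\epsilon)\|\xi\|_V\|\zeta\|_Z,\qquad
|\ddot M(\xi,\zeta)|\lesssim\beta\|\xi\|_V\|\zeta\|_V . \tag{2.15}
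$$

*The right-hand sides in (2.14), without the norms of $\zeta$, also bound $\|\omega'\dot{\mathsf L}\xi\|_2$ and $\|\ddot{\mathsf L}\xi\|_2$.*

*Proof. The geometry.* Since $\dot Y_0$ is even, $\ell^{-2}|\dot Y_0|+\ell^{-1}|\dot Y_0'|\lesssim\lambda$. Define $\lambda_0=1$, $\lambda_1=\lambda$ and $\lambda_2=\sigma\beta\ell^{-2}+\tilde\lambda$, where

$$
\tilde\lambda=\frac{|\ddot Y_0-\ddot Y_0(0)|}{\ell^2}+\frac{|\ddot Y_0'|+|\partial_s\ddot\eta_2|}{\ell}+|\partial_s\ddot\eta|+\mathcal M\nabla(\ddot X,\ddot Y)+\frac{\epsilon+\|\ddot u\|_{H^2}}{\ell^{2/3}} .
$$

By (2.4) and the Sobolev embedding, for $3\le r<\infty$,

$$
\|\ell^{1-3/r}\tilde\lambda\|_r\lesssim\epsilon+\|\ddot u\|_{H^2},\qquad
\|\ell^{1-3/r}\lambda_2\|_r\lesssim\beta,\qquad\lambda^2\lesssim\lambda_2 . \tag{2.16}
$$

Differentiating (2.1) gives $|\partial_t\ell^2|\lesssim\sigma^2\lambda(0)$ and $|\partial_t^2\ell^2|\lesssim\sigma\beta$. Hence $|\partial_t^i\ell^2|\lesssim\lambda_i\ell^2$. Moreover,

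$$
\partial_t(\mathcal E_kf)=\mathcal E_k\dot f-\ell^{-2}(\partial_t\ell^2)\,\mathcal E_{(yk)'}f .
$$

The new kernel has zero mass and zero first moment, so Lemma 2.1 applies to it. For $i=1,2$ we obtain

$$
|\partial_t^i\partial\Phi|\lesssim\lambda_i,\qquad|\partial_t^i\partial^2\Phi|\lesssim\ell^{-1}\lambda_i+\kappa_i .
$$

Here $\kappa_1=\mathcal M\nabla^2(\dot X,\dot Y)$ and $\kappa_2=\mathcal M\nabla^2(\ddot X,\ddot Y)+\lambda\kappa_1$. They satisfy $\|\kappa_1\|_6\lesssim\epsilon$ and $\|\kappa_2\|_2\lesssim\beta$. Put $\kappa_0=0$.

*The velocities.* Let $\psi^{(i)}=z\mathcal E\partial_t^i\mathsf q$. In absolute values we sum over the finitely many kernels that occur, and for $i=0$ we include $\psi_0$. Leibniz' rule in (2.7) gives

$$
|(\partial_t^n\mathsf V)\xi|\lesssim\sum_{i\le n}\lambda_{n-i}|\mathbf d\psi^{(i)}|,\qquad
|(\partial_t^n\mathsf L)\xi|\lesssim\lambda_n\langle\xi\rangle+\sum_{i\le n}\big(\lambda_{n-i}|\mathbf D\psi^{(i)}|+\kappa_{n-i}|\mathbf d\psi^{(i)}|\big), \tag{2.17}
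$$

where $\langle\xi\rangle=[\xi]+\|\phi\|_{H^1}$. From $j=b\times\partial_s\eta$ we have

$$
\begin{gathered}
\ell^{-2}|\partial_tj|\lesssim\epsilon\ell^{-1/3}\langle\xi\rangle,\qquad\ell^{-2}|\partial_t^2j|\lesssim\lambda_2\langle\xi\rangle,\\
\|\dot{\mathsf q}\|_{H^2}\lesssim\epsilon\|\phi\|_{H^1},\quad\|\dot{\mathsf q}\|_{W^{2,6}}\lesssim\epsilon\|\phi\|_{H^2},\quad
\|\ddot{\mathsf q}\|_{W^{2,p'}}\lesssim\beta\|\phi\|_{H^1},\quad\|\ddot{\mathsf q}\|_{H^2}\lesssim\beta\|\phi\|_{H^2}.
\end{gathered}
$$

These bound $\mathbf D\psi^{(i)}$ through (2.5) and Hardy's inequality, as in Lemma 2.2.

*First derivatives.* Let $\Lambda=\sup(\lambda\omega'/\omega)$, so that $\Lambda\gtrsim\epsilon$. Estimate $\kappa_1\mathbf d\psi^{(0)}$ in $L^6\cdot L^3$ by (2.2), and use $\omega'\in L^3(\mu)$ for the term $\mathcal M\nabla^2\dot{\mathsf q}$. This gives

$$
\|\omega'\dot{\mathsf L}\xi\|_2\lesssim\Lambda\|\xi\|_\omega,\qquad\|\omega^{-1}\dot{\mathsf L}\zeta\|_2\lesssim\Lambda|\zeta|_{\omega'} .
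$$

*Second derivatives.* Terms containing two first derivatives are bounded by $\alpha^2\|\xi\|_1\|\zeta\|_V$, since each derivative costs $\alpha\ell^{-1/2}$. For the terms with $\lambda_2$ and $\kappa_2$, (2.16) and (2.2) give

$$
\|\lambda_2\mathbf D\psi^{(0)}\|_2+\|\kappa_2\mathbf d\psi^{(0)}\|_2
\lesssim\beta\big(\|\ell^{-\theta_p}\mathbf D\psi^{(0)}\|_p+\|\mathbf d\psi^{(0)}\|_\infty\big)\lesssim\beta\|\xi\|_{\theta_p,p}.
$$

For the corresponding functions attached to $\zeta$ they give

$$
\|\ell^{\theta_p}\lambda_2\mathbf D\psi^{(0)}\|_{p'}+\|\ell^{\theta_p}\kappa_2\mathbf d\psi^{(0)}\|_{p'}
\lesssim\beta\big(\|\mathbf D\psi^{(0)}\|_2+\|\ell^{\theta_p}\mathbf d\psi^{(0)}\|_{r_*}\big)\lesssim\beta\|\zeta\|_V .
$$

The latter terms are paired with $\ell^{-\theta_p}\mathsf L\xi\in L^p$. The terms $\lambda_2\langle\cdot\rangle$ and $\mathbf D\psi^{(2)}$ obey the same two bounds.

Derivatives of the coefficients of $B$ and of $\mu$ contribute factors $\lambda_i$, which have just been treated. For the solid dissipation use $\nabla\dot\eta\in L^\infty$ and $\nabla\ddot\eta,\nabla b\in L^4$. This proves (2.14).

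Finally, the first bound in (2.17) and (2.11) give

$$
\|\lambda^{-1}\dot{\mathsf V}\zeta\|_2\lesssim\|\zeta\|_Z,\qquad
\|\dot{\mathsf V}\zeta\|_2\lesssim(|\dot\sigma|+\epsilon)\|\zeta\|_V,\qquad
\|\ell^{1/2}\ddot{\mathsf V}\zeta\|_2\lesssim\beta\|\zeta\|_V . \tag{2.18}
$$

The last one uses $\ell^{1/2}\lambda_2\in L^6$ and $\mathbf d\psi^{(0)}\in L^3$. The same bounds hold when derivatives fall on the measure $J\,d\mu$. They imply (2.15). ∎

## 3. Strong and reduced formulation

**Definition 3.1 (Strong solution).** A pair $(\eta,v)$ is a *strong solution* of (1.1) if the following hold.

1. We have $\eta\in L^\infty W^{3,p}\cap W^{2,\infty}H^2$, $v\in L^\infty H^1(\Omega(t))$ and $\partial_tv+v\cdot\nabla v\in L^\infty L^2(\Omega(t))$.
2. Each $\eta(t)$ is an orientation-preserving embedding of $Q$ into $\Omega$. Moreover $\operatorname{div}v=0$ and $v_{\rm rel}\cdot n=0$.
3. For almost every $t$,

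$$
\begin{aligned}
&\rho_s\int_Q\partial_{tt}\eta\cdot b'+DE(\eta)\langle b'\rangle+D_2R(\eta,\partial_t\eta)\langle b'\rangle\\
&\quad+\int_{\Omega(t)}\big(\rho_f(\partial_tv+v\cdot\nabla v)\cdot v'+2\nu\,\varepsilon v:\varepsilon v'\big)+a\int_{\partial\Omega(t)}v_{\rm rel}\cdot v'_{\rm rel}\,dS=0
\end{aligned}\tag{3.1}
$$

for all $(b',v')\in H^2(Q)\times H^1(\Omega(t))$ with $\operatorname{div}v'=0$ and $v'_{\rm rel}\cdot n=0$.

These test pairs include both the coupled and the fluid-only test functions of [CKS]. Before the first contact, the transport theorem turns (3.1) into the corresponding weak equations.

For a symmetric solution it suffices to use symmetric test pairs. By Lemma 2.2, these are the $\zeta\in V$ with $\phi'\in H^2$. Let $\eta=\eta_u$ with $\sigma>0$, and let $v$ be given by $\xi=(\phi,\psi_0)$. Then

$$
(\partial_tv+v\cdot\nabla v)\circ\Phi=\mathsf V\dot\xi+\mathcal R,\qquad
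\mathcal R=\dot{\mathsf V}\xi+\big((\nabla v)\circ\Phi\big)(\hat v-\dot\Phi).
$$

Define the functionals $N$ and $\mathcal P(u)$ by

$$
\begin{aligned}
N\zeta&=\rho_s\,c''(u)[\dot u,\phi]\int_Q(x-P)\cdot b'+\rho_f\int_S\mathcal R\cdot\hat v'J\,d\mu,\\
\mathcal P(u)\zeta&=DE(\eta_u)\langle b'\rangle-A(u,\phi').
\end{aligned}
$$

By (E), $\mathcal P$ depends only on $\nabla u$ and vanishes quadratically at $0$. The problem now reads

$$
\dot u=\phi,\qquad M\dot\xi+B\xi+Au=-\mathcal P(u)-N . \tag{3.2}
$$

## 4. Existence scheme

Fix $T>0$, $K\ge1$ and a smooth $\chi:[0,T]\to[0,1]$ with $\chi(0)=\chi(T)=1$. Let $f$ be a symmetric force, smooth in time with values in $L^2(Q)$ and vanishing for $t\le0$. It acts by $f\zeta=\int_Qf\cdot\phi'$, and we normalize it by

$$
\|f\|_{W^{1,\infty}(0,T;L^2)}+\|\dot f\|_{H^1(0,T;L^2)}\le1 . \tag{4.1}
$$

Let $0<m<\delta$ and $\vartheta=K\delta\chi^2$. A large constant $L$ is chosen below.

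Constants in $\lesssim$ remain independent of $T,K,\chi,L$, while constants in $\lesssim_*$ may depend on them. We take $\delta$ small in terms of these four quantities. Neither kind of constant, nor the threshold for $\delta$, depends on $m$.

### 4.1. The fixed point problem

Let $\mathcal X$ be the Banach space of triples $(\sigma,g,G)$ on $[0,T]$ with

$$
\sigma\in W^{2,3},\qquad g\in C(C^2)\cap C^1(W^{2,6})\cap W^{2,3}(H^2),\qquad G\in C^1(Z^*)\cap H^2(V^*).
$$

We require that $g(t)\in U$, that $g(t,P)=0$, and that $g,\dot g,G,\dot G$ vanish at $t=0$. Put $u=\sigma^2e+g$. Let $\mathcal O\subset\mathcal X$ be the bounded open set defined by

$$
\begin{gathered}
\min\sigma>m/2,\qquad\|g\|_{C(C^2)}<\epsilon_0/2,\qquad
\|\sigma\|_{W^{2,3}}+\|\dot g\|_{C(W^{2,6})}+\|\ddot g\|_{L^3H^2}<L\delta,\\
|||G|||:=\sup_t\big(\|G\|_{Z^*}+\|\dot G\|_{Z^*}\big)+\|\ddot G\|_{L^2V^*}<\delta^{11/10}.
\end{gathered}
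$$

The norms at time $t$ are those of the configuration $u(t)$. On $\overline{\mathcal O}$, Lemma 2.5 applies with $\epsilon=2L\delta$.

Given a triple in $\overline{\mathcal O}$ and $\tau\in[0,1]$, we solve, with zero initial data and with the forms of $u$,

$$
\dot w=\phi,\qquad M\dot\xi+B\xi+Aw=\mathsf f:=\tau\big(\delta f-\mathcal P(u)-G\big). \tag{4.2}
$$

Put $\gamma(t)=\phi_2(t,P)$ and $\Sigma(t)=\int_0^t\gamma/(2\sigma)$. Let $\varrho_m$ be a mollifier in time supported in $(0,m)$, and extend $N$ by zero to $t<0$. Define

$$
\mathcal T_\tau(\sigma,g,G)=\Big(m+\Sigma+2\vartheta-\min_{[0,T]}(\Sigma+\vartheta),\ \ w-w(\cdot,P),\ \ \varrho_m*N\Big). \tag{4.3}
$$

At a fixed point,

$$
\sigma\ge m+\vartheta,\qquad\phi=\gamma e+\dot g,\qquad\dot u=\phi+4\sigma\dot\vartheta e . \tag{4.4}
$$

So on an interval where $f$ and $\chi$ vanish, a fixed point of $\mathcal T_1$ solves (3.2) with $N$ mollified.

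**Lemma 4.1.** *For fixed $m$, the map $\mathcal T:[0,1]\times\overline{\mathcal O}\to\mathcal X$ is well defined, continuous and compact.*

*Proof.* For $\mathsf g\in L^2V^*$, consider the problem $\partial_t(M\xi)+B\xi+Aw=\mathsf g$, $\dot w=\phi$, with zero data. By Lemma 2.2 and (2.15), Galerkin's method gives a solution with

$$
\sup_t\big(M(\xi,\xi)+A(w,w)\big)+\|\xi\|_{L^2V}^2\lesssim\|\mathsf g\|^2_{L^2V^*}. \tag{4.5}
$$

It is unique, by the energy estimate for the time integral of a difference and Gronwall's lemma. In the rest of this proof, bounds may depend on $m$.

The time derivatives of (4.2) are

$$
\begin{aligned}
\partial_t(M\dot\xi)+B\dot\xi+A\dot w&=\dot{\mathsf f}-\dot B\xi,\\
\partial_t(M\ddot\xi)+B\ddot\xi+A\ddot w&=\ddot{\mathsf f}-\ddot B\xi-2\dot B\dot\xi-\ddot M\dot\xi-\dot M\ddot\xi .
\end{aligned}\tag{4.6}
$$

Their initial data vanish, because $\mathsf f(0)=\dot{\mathsf f}(0)=0$. Differentiating the Galerkin system for (4.2) once puts $(\dot w,\dot\xi)$ in the class (4.5). Then (2.12) bounds $\|\xi\|_{\theta_p,p}$, so $\dot B\xi\in H^1V^*$ by (2.14). Repeating the argument for the first equation in (4.6) puts $(\ddot w,\ddot\xi)$ in the class (4.5). Lemma 2.4 now bounds $w$ in $L^\infty W^{3,p}$ and $\dot w$ in $L^\infty W^{2,8}$.

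For compactness, let $H$ be the space with norm $\|\phi\|_{L^2(Q)}+\|\phi\|_{L^2(\partial Q)}+\|\psi_0\|_{H^1(S)}$. The embedding $Z\subset H$ is compact, and $N$ and $M\ddot\xi$ are bounded in $L^\infty H^*$. Hence $\varrho_m*N$ is compact in $C^2(Z^*)$.

Take a sequence of inputs. By (4.6) and the Aubin–Lions lemma, along a subsequence $M_n\ddot\xi_n$ converges in $C(V^*)$ and $\ddot w_n$ converges to some $\ddot w$ in $C(H^1)$. Test the second equation in (4.6) with $(\ddot w_n-\ddot w,0)$ and integrate the first term by parts in time. This gives $\int A(\ddot w_n,\ddot w_n-\ddot w)\to0$. So $\ddot w_n$ converges in $L^2H^2$, and by boundedness in $L^3H^2$. Interpolation with the bounds above gives compactness of the first two components of $\mathcal T$.

If the inputs converge, the limit solves the limiting problem (4.2), whose solution is unique. This gives continuity. ∎

### 4.2. Estimates independent of the gap

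At a fixed point, define the drag and the velocity with the translation removed by

$$
F=-\gamma B(\mathbf e^*,\mathbf e^*),\qquad\xi^\circ=\xi-\gamma\mathbf e^* .
$$

By (2.13),

$$
2\mathsf b\,\dot\Sigma=-F,\qquad\text{where }\mathsf b=\sigma B(\mathbf e^*,\mathbf e^*)\approx1 . \tag{4.7}
$$

**Proposition 4.2 (Uniform estimates).** *Every fixed point of $\mathcal T_\tau$ in $\overline{\mathcal O}$ satisfies*

$$
\sup_t\big(\|\xi^\circ\|_1+\|\dot\xi\|_{3/10}+\|\dot g\|_{W^{2,8}}+\|\ddot g\|_{H^2}+|F|\big)+\|\dot\xi\|_{L^2V}+\|\ddot\xi\|_{L^2V}\lesssim\delta, \tag{4.8}
$$

$$
\|\dot F\|_{L^3}+\|\sigma\|_{W^{2,3}}\le C(T,K,\chi)\,\delta, \tag{4.9}
$$

$$
\sup_t\big(\|\xi\|_{9/10}+\|g\|_{W^{3,p}}\big)\lesssim_*\delta^{3/5},\qquad
\sup_t\|\mathcal R\|_2+|||N|||\lesssim_*\delta^{6/5}. \tag{4.10}
$$

*Proof.* **Step 1: positivity of the gap.** By Young's inequality,

$$
\frac d{dt}\frac{\dot\sigma^5}{\sigma^2}=5\frac{\dot\sigma^4\ddot\sigma}{\sigma^2}-2\frac{\dot\sigma^6}{\sigma^3}\le C|\ddot\sigma|^3-\frac{\dot\sigma^6}{\sigma^3}.
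$$

Integrate over $(0,t)$, $(t,T)$ and $(0,T)$, using $\sigma(0),\sigma(T)\ge\delta$. This gives

$$
|\dot\sigma|\lesssim_*\delta^{3/5}\sigma^{2/5},\qquad\lambda\lesssim_*\delta^{3/5}\ell^{-3/5},\qquad
\|\alpha\|_{L^6}^2+\|\beta\|_{L^3}\lesssim_*\delta . \tag{4.11}
$$

We have $|\dot\vartheta|^2\le C(K,\chi)\delta\sigma$ and $\gamma=2\sigma(\dot\sigma-2\dot\vartheta)$. Hence

$$
|\gamma|\lesssim_*\min(\delta^{3/5}\sigma^{7/5},\alpha\sigma^{3/2}),\qquad|\dot\gamma|\lesssim_*\sigma\beta . \tag{4.12}
$$

**Step 2: estimates at fixed time.** Put

$$
\mathsf E=\delta+\sum_{i=1,2}\Big(\sup_t\big(M(\partial_t^i\xi,\partial_t^i\xi)+A(\partial_t^iw,\partial_t^iw)\big)^{1/2}+\|\partial_t^i\xi\|_{L^2V}\Big).
$$

Since $|||\mathcal P(u)|||\lesssim_*\delta^2$, we have $|||\mathsf f|||+\|\dot{\mathsf f}\|_{L^2V^*}\lesssim\delta$. Also $\|M\dot\xi\|_{Z^*}\lesssim\mathsf E$ by (2.10). Apply (2.12) to (4.2), using (2.8), (2.9) and (4.12):

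$$
\|\xi\|_{9/10}+\|\xi\|_{4/5,p}\lesssim_*\delta^{3/5}+\mathsf E,\qquad
\|\xi\|_1+\|\xi\|_{\theta_p,p}\lesssim_*\alpha+\mathsf E . \tag{4.13}
$$

By (2.14) and (4.11), it follows that

$$
|\dot B(\xi,\zeta)|\lesssim_*\delta^{1/5}\mathsf E\,|\zeta|_{3/10},\qquad
|\dot B(\xi,\zeta)|\lesssim_*\alpha(\alpha+\mathsf E)|\zeta|_{1/2}. \tag{4.14}
$$

Write the first equation in (4.6) as

$$
B\dot\xi+A\dot g=\mathsf g-\dot B\xi,\qquad\mathsf g=\dot{\mathsf f}-M\ddot\xi-\dot M\dot\xi . \tag{4.15}
$$

For small $\delta$ we have $\|\mathsf g\|_{Z^*}\lesssim\mathsf E':=\mathsf E+\delta^{1/2}\|\dot\xi\|_V$.

Test (4.15) with $\mathbf e^*$. The elastic term vanishes, and orthogonality gives

$$
B(\dot\xi,\mathbf e^*)=\dot\gamma B(\mathbf e^*,\mathbf e^*)+B((\ddot g,0),\mathbf e^*).
$$

Since $\|\ddot g\|_{H^2}\lesssim\mathsf E$, (2.9) and (2.13) yield $|\dot\gamma|\lesssim\mathsf E'\sigma^{4/5}$. Then (2.8) and (2.12) give $\|\dot\xi\|_{3/10}\lesssim\mathsf E'$, and the second term of $\mathsf E'$ is absorbed.

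Next test (4.15) with $(\phi'-\phi'(P),0)$, and use the last bound in (2.9) together with Lemma 2.4. Finally, apply (2.12) with $\theta=1/2$. Altogether,

$$
\sigma^{-4/5}|\dot\gamma|+\|\dot\xi\|_{3/10}+\|\dot g\|_{W^{2,8}}\lesssim\mathsf E,\qquad
\|\dot\xi\|_{1/2}\lesssim_*\beta+(1+\alpha)\mathsf E . \tag{4.16}
$$

**Step 3: energy estimate.** By Lemma 2.5, (4.13) and (4.16), the last four terms in the second equation of (4.6) have $V^*$-norm

$$
\lesssim_*\ \beta(\alpha+\mathsf E)+\alpha\big(\beta+(1+\alpha)\mathsf E\big)+\delta\|\ddot\xi\|_V .
$$

By (4.11), the $L^2(0,T)$-norm of this is $\lesssim_*\delta^{1/2}\mathsf E$. Apply (4.5) to both equations in (4.6), using (4.14) for the first. We obtain $\mathsf E\le C\delta+C_*\delta^{1/5}\mathsf E$, where $C$ is independent of $T,K,\chi,L$. Thus $\mathsf E\lesssim\delta$.

The solid part of $\xi^\circ$ is $\dot g$. So (2.12) and (2.9) give $\|\xi^\circ\|_1\lesssim\delta$. Testing (4.2) with $\mathbf e^*$ and with $\mathbf e$ gives

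$$
F=B((\dot g,0),\mathbf e^*)+(M\dot\xi-\mathsf f)\mathbf e^*=B(\xi^\circ,\mathbf e)+(M\dot\xi-\mathsf f)\mathbf e . \tag{4.17}
$$

Hence $|F|\lesssim\delta$, and (4.8) is proved.

The trace embedding $W^{1,p'}(Q)\to L^4(\partial Q)$ gives $|(\phi',0)|_{4/5,p'}\lesssim\|\phi'\|_{W^{1,p'}}$. Therefore (4.2), (4.13) and Lemma 2.4 give the first bound in (4.10).

**Step 4: the derivative of the drag.** We first show that

$$
\big\|\,\|(\ddot g,0)\|_{\omega_*}\big\|_{L^3(0,T)}\le C(T)\delta . \tag{4.18}
$$

Let $D(t,s)=\phi_2(t,s)-\phi_2(t,s/2)$, extended by zero to $t<0$. For $d=2^{-n}\pi$, let $\langle\cdot\rangle_d$ denote the quadratic mean over $d/2<s<d$. By (4.8), the embedding $W^{2,8}\subset C^{1,3/4}$ and (2.4),

$$
\langle D\rangle_d\lesssim\delta d^{7/4},\qquad\langle\dot D\rangle_d\lesssim\delta d,\qquad
\langle\ddot D\rangle_d\lesssim d^{1/2}\|\ddot\xi\|_V\ \text{ if }\sigma\lesssim d .
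$$

By (4.11), $\sigma^{3/5}$ is $1$-Lipschitz. So $\sigma(t)\le d$ implies $\sigma\lesssim d$ during the preceding time $d^{2/3}$. In that case, Taylor's formula in time gives

$$
\langle\dot D(t)\rangle_d\lesssim\delta d^{13/12}+d^{1/2}\int_{t-d^{2/3}}^t\|\ddot\xi\|_V .
$$

By Young's convolution inequality, the last term has $L^3$-norm $\lesssim\delta d^{19/18}$. Hence $\mathsf k(t)=\sum_{d\ge\sigma(t)}d^{-1.05}\langle\dot D(t)\rangle_d$ satisfies $\|\mathsf k\|_{L^3}\le C(T)\delta$. Since $\ddot g_2(s)=\sum_{n\ge0}\dot D(2^{-n}s)$, we get $\langle\ddot g_2\rangle_d\lesssim\delta\sigma+\mathsf k\,d^{1.05}$ for every $d$. Therefore

$$
\int_{\mathbb T}\frac{\omega_*^2\,\ddot g_2^2}{\ell^2}\,ds
\lesssim\sum_d\Big(\frac{\delta^2\sigma d}{(\sigma+d)^2}+\mathsf k^2d^{0.06}\Big)\lesssim\delta^2+\mathsf k^2 .
$$

The other parts of the norm are bounded by $\|\ddot g\|_{H^2}$. This proves (4.18).

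By (2.14) and (2.13), $|\dot B(\zeta,\mathbf e^*)|\lesssim\alpha\|\zeta\|_1$. Differentiating the orthogonality relation for $\mathbf e^*$ and using Lemma 2.3 with $w=\ell$ gives $|\partial_t\mathbf e^*|_1\lesssim\alpha$. Now differentiate the first expression in (4.17):

$$
|\dot F|\lesssim\|(\ddot g,0)\|_{\omega_*}+\delta+\alpha\delta .
$$

So $\|\dot F\|_{L^3}\le C(T)\delta$.

To bound $\ddot\sigma$ independently of $L$, we repeat Step 1 with $F$ in place of $\dot\sigma$. Let $I=\|F/\sqrt\sigma\|_{L^6}$. By (4.7) and an integration by parts,

$$
I^6\lesssim-\int_0^T\frac{F^5(\dot\sigma-2\dot\vartheta)}{\sigma^3}
\le C(T,K,\chi)\big(\delta^3+\delta I^4+\delta^{1/2}I^5\big).
$$

Thus $I^2\le C(T,K,\chi)\delta$. Orthogonality and (2.14) give $|\dot{\mathsf b}|\lesssim|\dot\sigma|/\sigma+\epsilon\sigma^{-1/3}$. Consequently

$$
|\ddot\Sigma|\lesssim|\dot F|+\frac{|F|(|F|+|\dot\vartheta|)}\sigma+\frac{\epsilon|F|}{\sigma^{1/3}},
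$$

and (4.9) follows.

**Step 5: the inertial remainder.** Mixed norms now refer to $dt$ and $\mu$. We first estimate third derivatives of the geometry. By (4.4) and (4.8), $\|(\partial_t^3u,0)\|_{L^2V}\lesssim_*\delta$.

Near $P$, the second coordinate of $\Gamma^{-1}$ is $x_2-P_2$ plus $x_1^2$ times a smooth function. Since $\eta_1$ and $\dot\eta_1$ vanish at $s=0$,

$$
|\partial_t^3Y_0|\lesssim|\partial_t^3\eta_2|+|s|\big(|\partial_t^3\eta|+\alpha\beta\big).
$$

Differentiate (2.1) and $\Phi$ a third time. We find that $|\partial_t^3\partial\Phi|$, $\ell^{-2}|\partial_t^3\ell^2|$ and $\lambda\lambda_2$ have a majorant $\lambda_3$ with

$$
\|\lambda_3\|_2\lesssim\|(\partial_t^3u,0)\|_V+\alpha\beta .
$$

For $\ell^2$ this uses that the map $\varphi\mapsto\sigma^3\ell^{-2}\int\varphi\,\ell^{-2}ds$ is bounded on $L^2(\ell^2ds)$. For $\lambda\lambda_2$ it uses $\|\lambda\|_6\|\lambda_2\|_3\lesssim\alpha\beta$. So the first bound in (2.17) holds for $n=3$, with $\|\lambda_3\|_{L^2L^2}\lesssim_*\delta$.

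The leading term of $\partial_t^3q$ is

$$
\int_0^sb\times\partial_s\partial_t^3\eta=b\times\partial_t^3\eta-\int_0^s\partial_sb\times\partial_t^3\eta .
$$

Since $\|b\|_{C^1}\lesssim_*\delta$ and $|b|\lesssim_*\delta\ell$, the first inequality in (2.11) gives $\|\mathbf d\psi^{(3)}\|_{L^2L^2}\lesssim_*\delta^2$. The other terms of $(\partial_t^3\mathsf V)\xi$ are products in $L^2\cdot L^4$, $L^3\cdot L^3$ and $L^6\cdot L^2$. Hence

$$
\|(\partial_t^3\mathsf V)\xi\|_{L^2L^{4/3}}\lesssim_*\delta^{6/5}.
$$

By (4.11) and (4.16), $\sigma^{1/5}\beta\lesssim_*\delta$. So $\|\lambda_2\|_{L^\infty L^{5/2}}\lesssim_*\delta$ by (2.16). By (2.2) and (4.13), $\|\mathbf d\psi^{(0)}\|_{L^\infty L^{10}}\lesssim_*\delta^{3/5}$. With (2.17) and Lemma 2.5 this gives

$$
\|\ell^{-1}\dot{\mathsf V}\xi\|_{L^\infty L^2}+\|\ddot{\mathsf V}\xi\|_{L^\infty L^2}\lesssim_*\delta^{6/5}.
$$

The terms $\dot{\mathsf V}\dot\xi$, $\ddot{\mathsf V}\dot\xi$ and $\dot{\mathsf V}\ddot\xi$ are covered by (2.18).

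For the convective part of $\mathcal R$, put $\mathsf G=(\nabla v)\circ\Phi$ and $\mathsf a=\hat v-\dot\Phi$. We use Lemma 2.5, Steps 2 and 3, inequality (2.2), and the identity $\Phi=\eta-\int_z^1\ell^2\partial_2\Phi\,dz$. They show that each of the following holds with norm $\lesssim_*\delta^{3/5}$:

$$
\begin{gathered}
\ell^{-9/10}\mathsf G\in L^\infty L^2,\qquad\ell^{-4/5}\mathsf G\in L^\infty L^p,\qquad\ell^{-3/10}\dot{\mathsf G}\in L^\infty L^2,\qquad\ddot{\mathsf G}\in L^2L^2,\\
\ell^{1/5}\mathsf a\in L^\infty L^\infty,\qquad\dot{\mathsf a}\in L^\infty L^4,\qquad\ell^{4/5}\dot{\mathsf a}\in L^\infty L^{r_*},\qquad\ell^{-1}\ddot{\mathsf a}\in L^2L^2 .
\end{gathered}
$$

It follows that $\|\ell^{-3/5}\mathcal R\|_{L^\infty L^2}+\|\dot{\mathcal R}\|_{L^\infty L^2}\lesssim_*\delta^{6/5}$. Test velocities satisfy

$$
\|\ell^{-1}\hat v'\|_2+\|\hat v'\|_4+\|\ell\hat v'\|_{r_*}\lesssim\|\zeta\|_V .
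$$

These three norms pair with $\ddot{\mathsf G}\mathsf a$, $\dot{\mathsf G}\dot{\mathsf a}$ and $\mathsf G\ddot{\mathsf a}$ respectively. So $\ddot{\mathcal R}$ acts on test velocities with $L^2V^*$-norm $\lesssim_*\delta^{6/5}$. Derivatives falling on $\hat v'J\,d\mu$ are handled by (2.18) and (4.11). The solid part of $N$ is $O(\delta^2)$. This proves (4.10). ∎

**Corollary 4.3.** *For a suitable $L=L(T,K,\chi)$, all small $\delta$ and all $m\in(0,\delta)$, the map $\mathcal T_1$ has a fixed point in $\mathcal O$.*

*Proof.* The norms of $V$ and $Z$ at times differing by at most $m$ are comparable, because $\sigma\ge m/2$ and $\dot\sigma$ is small. Hence $|||\varrho_m*N|||\lesssim_*\delta^{6/5}$ at a fixed point. Choose $L$ large in terms of the constants in (4.8) and (4.9), and then $\delta$ small. By Proposition 4.2, no fixed point lies on $\partial\mathcal O$.

The map $\mathcal T_0$ is constant, with value $(m+2\vartheta-\min\vartheta,0,0)\in\mathcal O$. By Lemma 4.1, the Leray–Schauder degree of $\mathrm{id}-\mathcal T_1$ equals one. ∎

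### 4.3. Passing to the limit with the amplitude $\delta\to0$

Both limit passages use the following observation. Let $u_n\to u$ in $C^2$. Fix $\zeta$ with $\phi'\in H^2$ and with $\psi_0'$ vanishing near $s=0$. Then $|\zeta|_{3/5}$ is bounded uniformly in $n$. On $\{\ell\ge d\}$, the coefficients of the forms converge uniformly and $\mathsf L_n\zeta$ converges strongly. By (2.10), the contributions of $\{\ell_n<d\}$ to $B_n(\xi_n,\zeta)$ and to $\int\mathsf h_n\cdot\hat v_n'\,d\mu$ are at most

$$
Cd^{3/10}\|\xi_n\|_{9/10}\qquad\text{and}\qquad Cd^{2/5}\|\mathsf h_n\|_2 . \tag{4.19}
$$

So these expressions pass to weak limits whenever the norms in (4.19) are bounded.

Let $M_0,B_0,V_0$ belong to the contact configuration $u=0$. The *pinned problem* is to find $W$ and $\Xi=(\dot W,\Psi_0)$, starting from zero, such that

$$
W(t,P)=0,\qquad M_0(\dot\Xi,\zeta)+B_0(\Xi,\zeta)+A(W,\phi')=f\zeta \tag{4.20}
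$$

for all $\zeta\in V_0$ with $\phi'\in H^2$. Such test functions have $\phi'(P)=0$. The reaction at the pin is

$$
F_f=B_0(\Xi,\mathbf e)+M_0(\dot\Xi,\mathbf e)-\int_Qf\cdot e .
$$

**Proposition 4.4.** *Problem (4.20) has a unique solution with $\Xi\in H^1V_0$ and $\dot W\in L^\infty H^2$. Under (4.1) it satisfies, with a constant independent of $T$,*

$$
\sup_t\big(\|\Xi\|_1+|F_f|\big)+\|\dot\Xi\|_{L^2V_0}\lesssim1 . \tag{4.21}
$$

*As $\delta\to0$, the fixed points of $\mathcal T_1$ satisfy $F/\delta\to F_f$ in $C([0,T])$, uniformly in $m$.*

*Proof.* Uniqueness follows by testing with $\Xi$. Take any sequence of fixed points with $\delta\to0$. By Proposition 4.2, $u\to0$ in $C(C^2)$, and a subsequence of $(g,\xi^\circ)/\delta$ has a weak limit $(W,\Xi)$. The difference $(\xi-\xi^\circ)/\delta$ has $V$-norm $\lesssim\sigma^{1/2}$, which tends to zero. Also $\mathsf f/\delta\to f$.

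By (4.19) we obtain (4.20) when $\psi_0'$ vanishes near $s=0$. Cutting off in $s$ shows that such $\psi_0'$ are dense. The second expression in (4.17) gives $F/\delta\to F_f$ in distributions, and (4.9) makes the convergence uniform. The bound (4.21) is inherited from (4.8). ∎

By linearity and translation in time, $F_f$ is defined for every smooth $f$ that vanishes for large negative times.

**Lemma 4.5 (The free reaction can change sign).** *There are $0<t_0<t_1<t_2$ and a symmetric $f\in C_c^\infty((0,t_0)\times Q)$ with $F_f(t_1)>0>F_f(t_2)$.*

*Proof.* For $f=b(t)\varphi(x)$ we have $F_f=k_\varphi*b$. By (4.21), $k_\varphi$ is a distribution of order at most two. It is supported in $[0,\infty)$ and depends linearly and continuously on the symmetric field $\varphi\in L^2(Q)$.

We first show that $k_e\ne0$. Take $f=b(t)e$ with $b=1$ for $t\ge1$. For these times,

$$
\frac d{dt}\Big(\tfrac12M_0(\Xi,\Xi)+\tfrac12A(W,W)-\int_QW\cdot e\Big)=-B_0(\Xi,\Xi).
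$$

The bracket is bounded below because $W(P)=0$. Together with (4.21), this gives $\Xi,\dot\Xi\in L^2(0,\infty;V_0)$. Moreover, by (2.10) and interpolation,

$$
|B_0(\Xi,\mathbf e)|\lesssim\|\ell^{-3/4}\mathsf L\Xi\|_2\lesssim\|\Xi\|_{V_0}^{1/4}\|\Xi\|_1^{3/4}.
$$

Hence $F_f(t_n)\to-|Q|$ along some sequence $t_n\to\infty$, so $k_e\neq0$.

Let $\mathcal Z$ be the space of restrictions $F_f|_{(0,\infty)}$ for symmetric $f\in C_c^\infty((-\infty,0)\times Q)$. If $\dim\mathcal Z\ge2$, we can prescribe the values of $F_f$ at two suitable times, and a time shift proves the lemma.

Suppose instead that $\dim\mathcal Z\le1$. The space consists of continuous functions and is invariant under left shifts. So it is contained in the span of one exponential $\exp(-z_0t)$. For symmetric $\varphi\in C_c^\infty(Q)$, the distribution $(\partial_t+z_0)k_\varphi$ is then supported at $0$. It equals $\Pi_\varphi(\partial_t)$ applied to the Dirac mass, for a polynomial $\Pi_\varphi$ of degree at most three.

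On compactly supported fields, $A$ and $B_0$ are given by constant-coefficient differential operators $\mathcal A$ and $\mathcal B$. The motion $W=b(t)\varphi$, with the fluid at rest, solves (4.20) for

$$
f=\rho_s\ddot b\,\varphi+\dot b\,\mathcal B\varphi+b\,\mathcal A\varphi,
$$

and its reaction is zero. Therefore

$$
\rho_sz^2\Pi_\varphi(z)+z\Pi_{\mathcal B\varphi}(z)+\Pi_{\mathcal A\varphi}(z)=0 .
$$

This is impossible for a nonzero $\Pi_\varphi$ of maximal degree. So all $\Pi_\varphi$ vanish, and hence so do all $k_\varphi$. By density $k_e=0$, a contradiction. ∎

### 4.4. Passing to the limit with the minimal gap $m\to0$

*Proof of Theorem 1.1.* Take $f,t_0,t_1,t_2$ from Lemma 4.5. Put $T=t_2+1$ and normalize $f$ by (4.1). Choose $d>0$ so small that

- $t_0<t_1-d$ and $t_2+d<T$;
- $F_f>0$ on $[t_1-d,t_1+d]$;
- $F_f<0$ on $[t_2-d,t_2+d]$.

Let $\chi=0$ on $\mathcal I=[t_1,t_2]$ and $\chi=1$ outside $(t_1-d,t_2+d)$. By (4.7) and (4.8), $|\dot\Sigma|\le C_1\delta$ with $C_1$ independent of $K$. Put $K=1+2C_1T$.

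Fix a small $\delta$, and consider the fixed points of Corollary 4.3 for $m\in(0,\delta)$. By Proposition 4.4 and (4.7), there is $c>0$, independent of $\delta$ and $m$, with

$$
\dot\Sigma\le-c\delta\ \text{ on }[t_1-d,t_1+d],\qquad\dot\Sigma\ge c\delta\ \text{ on }[t_2-d,t_2+d].
$$

This and the choice of $K$ show that $\Sigma+\vartheta$ attains its minimum in $\mathcal I$. By (4.3),

$$
\min_{\mathcal I}\sigma=m,\qquad\sigma(t_1)\ge cd\delta,\qquad\sigma(t_2)\ge cd\delta . \tag{4.22}
$$

On $\mathcal I$ we have $f=0$ and $\dot u=\phi$. Thus the associated pair $(\eta_m,v_m)$ satisfies the kinematic conditions exactly. It satisfies (3.1) up to the error $N-\varrho_m*N$, which is $O(m)$ in $Z^*$ by (4.10). Its fluid acceleration is $(\mathsf V\dot\xi+\mathcal R)\circ\Phi^{-1}$. By Proposition 4.2, it obeys the norm bounds of Theorem 1.1 uniformly in $m$.

Let $m\to0$. Along a subsequence, $\sigma_m\to\sigma$ in $C^1(\mathcal I)$ and $\eta_m\to\eta$ in $C(\mathcal I;C^2)$, while the other quantities converge weakly-$*$. By (4.8), the velocities converge strongly in $L^2$ on compact subsets of the space-time fluid domain. So the limit of the accelerations is $\partial_tv+v\cdot\nabla v$.

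By (4.10) and (4.19), we can pass to the limit in (3.1), integrated against a function of time, whenever $\psi_0'$ vanishes near $s=0$. On the open set of times where $\sigma>0$, this restriction on $\psi_0'$ is unnecessary. At times where $\sigma=0$, it is removed by density. Using countable dense sets of test functions, we obtain (3.1) for almost every $t\in\mathcal I$. Thus $(\eta,v)$ is a strong solution of the unforced problem on $\mathcal I$.

Since $Y_0\approx\sigma^2+s^2$, we have $h\approx\sigma^2$, and $P$ is the only possible point of contact. By (4.22), $h\gtrsim(cd\delta)^2$ at both ends of $\mathcal I$, and $\sigma(t_*)=0$ at an interior time $t_*$. There $\dot\sigma(t_*)=0$, so (4.9) gives $\sigma(t)\le C\delta|t-t_*|^{5/3}$. Shifting time by $t_1$ proves the theorem with $T_0=t_2-t_1$. ∎
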